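\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbF}{\mathbb F}

\begin{document}
\title[Bimodules and their fibres]{Bimodules in the Cuntz algebra and in groupoid C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we classify all norm closed bimodules over the diagonal in the C$^*$-algebra of an amenable \'etale groupoid with arbitrary isotropy. An element belongs to a bimodule exactly when, for each pair of units, it agrees with some member of the bimodule on the arrows between them. We determine which families of fibres occur and prove an exact distance formula.

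For the Cuntz algebra this gives an explicit list of all bimodules over the natural masa. Hopenwasser and Peters had described the gauge invariant ones.

We also show that amenability cannot be weakened to exactness, even for free group actions. The same example disproves the spectral theorem for weak$^*$ closed bimodules over a Cartan subalgebra, and gives a discrete group whose Fourier algebra fails Ditkin's condition at infinity.
\end{abstract}
\maketitle

\section{Introduction}

For an amenable principal groupoid, the spectral theorem of Muhly and Solel~\cite{MS} matches the closed bimodules over the diagonal with the open subsets of the groupoid. Isotropy destroys this correspondence. Hopenwasser and Peters~\cite{HP} showed that a bimodule in the Cuntz algebra $O_n$ comes from an open set if, and only if, it is gauge invariant. Their theorem was extended to graph algebras in~\cite{HPP}, to higher rank graphs in~\cite{Hop}, and to groupoids graded by a discrete group in~\cite{LQH}; see also~\cite{Kom} on bimodules spanned by normalizers. For principal groupoids, amenability has been relaxed to various approximation properties~\cite{BEFPR,AAK,LQH}.

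These results say when a bimodule comes from an open set, and do not describe the remaining bimodules. The closest work in that direction concerns ideals. Christensen and Neshveyev~\cite{CN2} studied the isotropy fibres of an ideal, and Gonzales and Hume~\cite[Theorem 2.5]{GH} showed that these fibres determine the ideal when the groupoid is amenable and second countable.

Here we treat all bimodules. Section~\ref{S:review} attaches to a bimodule one closed subspace for each pair of units. Theorem~\ref{T:spec}, in section~\ref{S:spec}, shows for every amenable \'etale groupoid that these fibres determine the bimodule, and says exactly which families of fibres occur. No grading, countability assumption or further condition on the isotropy is needed. In section~\ref{S:Cuntz} we make the classification explicit for $O_n$ and recover the theorem of~\cite{HP} from it.

It is natural to ask whether amenability can be dropped. For groupoids which are not inner exact, ideals already give counterexamples (see~\cite{FK}). In section~\ref{S:fail} we give a counterexample for a free minimal action of an exact group, and another for a non-free action of a group with the approximation property. The first also settles the von Neumann algebra version of the problem. That version was stated in~\cite[Theorem 2.5]{MSS}; its proofs contain gaps, and Cameron, Pitts and Zarikian record it as a conjecture~\cite[Conjecture 2.1.5]{CPZ}. We show that it is false.

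We end the introduction by fixing notation. Throughout, $G$ is a locally compact Hausdorff \'etale groupoid with unit space $X$ and range and source maps $r$ and $s$. We put $G_x=s^{-1}(x)$, $G^x=r^{-1}(x)$ and $G^x_y=G^x\cap G_y$. Let $A=C^*_r(G)$ and $D=C_0(X)$. Elements of $A$ are regarded as continuous functions on $G$, so that
\[
(fag)(\gamma)=f(r(\gamma))\,a(\gamma)\,g(s(\gamma))\qquad (f,g\in D).
\]
A \emph{bimodule} is a norm closed subspace $B\subseteq A$ with $DB\subseteq B$ and $BD\subseteq B$. Its \emph{spectrum} $\sigma(B)$ is the open set of points at which some member of $B$ is non-zero. For open $P\subseteq G$, the bimodule $A(P)$ consists of the elements which vanish off $P$. As in~\cite{HP}, $B$ is \emph{reflexive} if $B=A(\sigma(B))$.

\section{Review of \'etale groupoids and their fibres}\label{S:review}

For the basic facts we refer to~\cite[Section 5.6]{BO}. If $c\in C_c(G)$ is supported in an open bisection, then $\|c\|=\|c\|_\infty$. Hence the two norms are equivalent on the functions supported in a fixed compact set.

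The groupoid $G$ is \emph{amenable} if, for every compact $C\subseteq G$ and $\delta>0$, there is a non-negative $\mu\in C_c(G)$ such that
\begin{equation}\label{amen}
\sum_{g\in G_{r(\gamma)}}\mu(g)>1-\delta,\qquad
\sum_{g\in G_{r(\gamma)}}|\mu(g)-\mu(g\gamma)|<\delta\qquad(\gamma\in C),
\end{equation}
and $\sum_{g\in G_x}\mu(g)\le1$ for all $x\in X$. Amenability is equivalent to nuclearity of $A$, and it passes to the isotropy groups $G^x_x$.

For a finite set $F\subseteq X$, let $G(F)$ be the discrete groupoid $r^{-1}(F)\cap s^{-1}(F)$ and let $A_F=C^*_r(G(F))$. Write $a_F$ for the restriction of $a$ to $G(F)$. The image of $a_F$ in a regular representation of $G(F)$ is a compression of the image of $a$ in a regular representation of $G$. So $a\mapsto a_F$ is a contraction from $A$ to $A_F$, with dense range.

We view elements of $A_F$ as $F\times F$ matrices. The $(x,y)$ corner $A_{x,y}$ is a space of functions on $G^x_y$, normed as convolution operators from $\ell^2(G^y_y)$ to $\ell^2(G^x_y)$. It does not depend on $F$, and it is zero when $G^x_y$ is empty. The $(x,y)$ entry of $a_F$ is $a_{x,y}=a|_{G^x_y}$. For a subset $B\subseteq A$, put
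\[
B_F=\{b_F\mid b\in B\},\qquad B_{x,y}=\{b_{x,y}\mid b\in B\}.
\]
We call the $B_{x,y}$ the \emph{fibres} of $B$. If $B$ is a bimodule, then $B_F$ consists of all matrices with entries in the fibres, since $D$ separates the points of $F$.

\emph{From now until section~\ref{S:fail}, $G$ is amenable.} For a single point, the next proposition is essentially contained in~\cite{CN1}.

\begin{proposition}\label{P:local}
Let $a\in A$, let $F\subseteq X$ be finite and let $t>\|a_F\|$. Then there is $f\in C_c(X)$, with $0\le f\le1$ and $f=1$ on a neighborhood of $F$, such that $\|faf\|<t$.
\end{proposition}

\begin{proof}
We may assume that $a\in C_c(G)$. The functions $f\in C_c(X)$ with $0\le f\le1$ and $f=1$ near $F$ form a decreasing net $\mathcal F$. For each $g\in\mathcal F$ we eventually have $gf=f$, so the net converges strongly to a projection $p\in A^{**}$.

Let $c\in C_c(G)$. If $c$ vanishes on $r^{-1}(F)$, then $\|fc\|\to0$ by Dini's theorem, so $pc=0$. In the same way, $c_F=0$ implies $pcp=0$.

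Let $\mathcal C$ be the $*$-algebra of those $c\in C_c(G)$ which vanish on every arrow having exactly one end in $F$. Restriction is a $*$-homomorphism from $\mathcal C$ onto $C_c(G(F))$. If $c\in\mathcal C$ and $g\in\mathcal F$, then $c-cg$ vanishes on $r^{-1}(F)$. Hence $pc=pcp$, and on taking adjoints we see that $p$ commutes with $\mathcal C$. Thus $c_F\mapsto pcp$ is a well defined $*$-representation of $C_c(G(F))$. This algebra is a finite direct sum of matrix algebras over group algebras of amenable groups, so the representation is contractive for the reduced norm. Taking $c\in\mathcal C$ with $c_F=a_F$, we get $\|pap\|=\|pcp\|\le\|a_F\|<t$.

Suppose that $\|faf\|\ge t$ for every $f\in\mathcal F$. Choose $\psi_f$ in the unit ball of $A^*$ with $\psi_f(faf)\ge t$, and let $\psi$ be a weak$^*$ cluster point of the functionals $b\mapsto\psi_f(fbf)$. Then $\psi(gag)=\psi(a)\ge t$ for all $g\in\mathcal F$. So $\psi(pap)\ge t$, a contradiction.
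\end{proof}

\begin{definition}
A \emph{field} is a family $V=(V_{x,y})_{x,y\in X}$ of closed subspaces $V_{x,y}\subseteq A_{x,y}$. It is \emph{open} if $(x,y)\mapsto\dist(a_{x,y},V_{x,y})$ is upper semicontinuous on $X\times X$ for every $a\in A$. We write $V_F$ for the set of matrices in $A_F$ with entries in $V$, and define a bimodule by
\[
A(V)=\{a\in A\mid a_{x,y}\in V_{x,y}\text{ for all }x,y\in X\}.
\]
\end{definition}

\begin{proposition}\label{P:field}
The fibres of a bimodule $B$ form an open field. In particular, restriction maps $A$ onto $A_{x,y}$.
\end{proposition}

\begin{proof}
Suppose that $c\in A$ and $\|c_{x,y}\|<t$. Take $f_0,g_0\in C_c(X)$ equal to $1$ near $x$ and near $y$, respectively, with $f_0(y)=g_0(x)=0$ if $x\ne y$. Proposition~\ref{P:local}, applied to $f_0cg_0$ and $\{x,y\}$, gives $f,g\in C_c(X)$, equal to $1$ near $x$ and near $y$, respectively, with $\|fcg\|<t$.

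Taking $c\in B$, we see that every element of $B_{x,y}$ of norm less than $t$ lifts to an element of $B$ of norm less than $t$. So $B_{x,y}$ is complete. Taking $c=a-b$ with $b\in B$, we see that the inequality $\dist(a_{x,y},B_{x,y})<t$ persists on a neighborhood of $(x,y)$.
\end{proof}

\section{The spectral theorem for bimodules}\label{S:spec}

In the principal case one approximates $a\in A$ by its pointwise products with compactly supported positive definite functions. When there is isotropy, such products need not stay in the bimodule generated by $a$. We use maps built from $D$ alone.

A \emph{partition} is a finite family of non-negative functions $\eta_i\in C_c(X)$ with $\sum\eta_i^2\le1$. For $c_i$ in $A$, or in $A_F$, we have
\begin{equation}\label{row}
\Bigl\|\sum_i\eta_ic_i\eta_i\Bigr\|\le\max_i\|c_i\|,
\end{equation}
because the row $(\eta_i)$ is a contraction. The following construction is modelled on the almost invariant partitions of unity used with property A in coarse geometry.

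\begin{proposition}\label{P:part}
For $a\in A$ and $\eps>0$ there is $N\ge1$ with the following property. Suppose that an open set $U_F\supseteq F$ is given for each $F\subseteq X$ with $|F|\le N$. Then there is a partition $(\eta_i)$ such that each $\eta_i$ is supported in some $U_F$ and $\|a-\sum\eta_ia\eta_i\|<\eps$.
\end{proposition}

\begin{proof}
Choose finitely many $c_j\in C_c(G)$, each supported in an open bisection, with $\|a-\sum c_j\|<\eps/3$. Let $C$ be the union of their supports. Choose $\delta>0$ with $2\delta\sum\|c_j\|<\eps/3$ and take $\mu$ as in~\eqref{amen}. Let $N$ be such that $K=\supp\mu$ is covered by $N$ bisections. For $w\in X$, the set $F(w)=s(K\cap G^w)$ then has at most $N$ points.

Given the sets $U_F$, put
\[
O_w=X\setminus r\bigl(K\setminus s^{-1}(U_{F(w)})\bigr).
\]
This is an open neighborhood of $w$. Choose finitely many non-negative $h_i\in C_c(O_{w_i})$ with $\sum h_i=1$ on $r(K)$, and define
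\[
\eta_i(x)=\Bigl(\sum_{g\in G_x}\mu(g)h_i(r(g))\Bigr)^{1/2}.
\]
These functions form a partition. The support of $\eta_i$ lies in the compact set $s(K\cap r^{-1}(\supp h_i))$, which is contained in $U_{F(w_i)}$.

Let $\gamma\in C\cap G^x_y$. Since $\eta_i(y)^2=\sum_{g\in G_x}\mu(g\gamma)h_i(r(g))$, we have $\sum_i|\eta_i(x)^2-\eta_i(y)^2|<\delta$. Therefore
\[
1\ge\sum_i\eta_i(x)\eta_i(y)\ge\sum_i\min\{\eta_i(x)^2,\eta_i(y)^2\}>1-2\delta.
\]
So $\|c_j-\sum_i\eta_ic_j\eta_i\|\le2\delta\|c_j\|$ for each $j$, and~\eqref{row} finishes the proof.
\end{proof}

\begin{proposition}\label{P:glue}
Let $M\subseteq A$ be a non-empty set such that $\sum\eta_ic_i\eta_i\in M$ whenever $c_i\in M$ and $(\eta_i)$ is a partition. Then, for all $a\in A$,
\[
\dist(a,M)=\sup_{F\text{ finite}}\dist(a_F,M_F).
\]
\end{proposition}

\begin{proof}
Restriction is contractive, so the left side is at least the right side. Let $t$ exceed the right side. For each finite $F$, Proposition~\ref{P:local} gives $c^F\in M$ and $f^F\in D$, equal to $1$ on an open set $U_F\supseteq F$, with $\|f^F(a-c^F)f^F\|<t$. Given $\eps>0$, take a partition as in Proposition~\ref{P:part}, with $\supp\eta_i\subseteq U_{F_i}$. Since $\eta_i=\eta_if^{F_i}$, inequality~\eqref{row} gives
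\[
\Bigl\|a-\sum\eta_ic^{F_i}\eta_i\Bigr\|
\le\eps+\Bigl\|\sum\eta_if^{F_i}(a-c^{F_i})f^{F_i}\eta_i\Bigr\|\le\eps+t.\qedhere
\]
\end{proof}

\begin{theorem}[Spectral Theorem for Bimodules]\label{T:spec}
Let $G$ be an amenable \'etale groupoid.
\begin{enumerate}
\item For every bimodule $B$ and every $a\in A$,
\[
\dist(a,B)=\sup_{F\text{ finite}}\dist(a_F,B_F).
\]
\item An element $a$ belongs to $B$ if, and only if, for all $x,y\in X$ there is $b\in B$ with $a=b$ on $G^x_y$.
\item The map $B\mapsto(B_{x,y})$ is an order isomorphism from the bimodules onto the open fields. Its inverse is $V\mapsto A(V)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) is Proposition~\ref{P:glue} with $M=B$. If $a_{x,y}\in B_{x,y}$ for all $x,y$, then $a_F\in B_F$ for all $F$; so (2) follows from (1).

By (2) and Proposition~\ref{P:field}, it remains to prove that $A(V)_{x,y}=V_{x,y}$ for every open field $V$. We use successive approximation, as in Michael's selection theorem~\cite{Mic}. Put
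\[
\rho(a)=\sup_{F\text{ finite}}\dist(a_F,V_F).
\]
This is a seminorm, dominated by the norm, with kernel $A(V)$.

We first lift $v\in V_{x,y}$ to an element on which $\rho$ is small. Choose $a\in A$ with $a_{x,y}=v$, let $\eps>0$, and take $N$ from Proposition~\ref{P:part}. Since $V$ is open, $\dist(a_{x',y'},V_{x',y'})<\eps/N^2$ on a neighborhood $W\times W'$ of $(x,y)$. Let $f\in C_c(W)$ and $g\in C_c(W')$ be any functions with values in $[0,1]$ and $f(x)=g(y)=1$, and put $b=fag$. Then $b_{x,y}=v$, and every entry of $b$ is within $\eps/N^2$ of an element of the corresponding fibre of $V$.

Let $E\subseteq X$ be finite, and apply Proposition~\ref{P:part} to $a$ with $U_F=X\setminus(E\setminus F)$. Each set $E_i=\{z\in E\mid\eta_i(z)\ne0\}$ has at most $N$ points, so there is $v_i\in V_{E_i}\subseteq V_E$ with $\|b_{E_i}-v_i\|\le\eps$. Also
\[
\Bigl\|b-\sum\eta_ib\eta_i\Bigr\|=\Bigl\|f\Bigl(a-\sum\eta_ia\eta_i\Bigr)g\Bigr\|<\eps.
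\]
By~\eqref{row}, the element $\sum\eta_iv_i\eta_i$ of $V_E$ is within $2\eps$ of $b_E$. Thus $\rho(b)\le2\eps$.

For $\delta>0$, let $M^\delta=\{b\in A\mid\rho(b)\le\delta\}$. Given a finite set $F$ containing $x$ and $y$, we can take $f$ and $g$ above to vanish on $F\setminus\{x\}$ and $F\setminus\{y\}$, respectively. Adding such lifts, one for each entry, we find that $V_F\subseteq(M^\delta)_F$. By~\eqref{row}, $M^\delta$ satisfies the hypothesis of Proposition~\ref{P:glue}. Hence
\[
\dist(a,M^\delta)\le\rho(a)\qquad(a\in A,\ \delta>0).
\]

Now let $v\in V_{x,y}$ and $\delta>0$, and choose a lift $b_0\in M^\delta$ of $v$. Inductively choose $b_{j+1}$ with $\rho(b_{j+1})\le2^{-j-1}\delta$ and $\|b_{j+1}-b_j\|\le2^{1-j}\delta$. The limit $b$ lies in $A(V)$, and $\|b_{x,y}-v\|\le4\delta$. So $A(V)_{x,y}$ is dense in $V_{x,y}$. It is closed by Proposition~\ref{P:field}.
\end{proof}

If $G$ is principal, each $A_{x,y}$ has dimension at most one, and (2) says that every bimodule is reflexive. This is the theorem of~\cite{MS}. In general, Theorem~\ref{T:spec} also classifies the closed algebras between $D$ and $A$.

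\begin{corollary}
A bimodule $B$ is an algebra if, and only if, $B_{x,y}B_{y,z}\subseteq B_{x,z}$ for all $x,y,z$. It is self-adjoint if, and only if, $B_{x,y}^*=B_{y,x}$ for all $x,y$. It contains $D$ if, and only if, each $B_{x,x}$ contains the unit of $A_{x,x}$.
\end{corollary}

\begin{proof}
For $a,b\in A$ we have the norm limits
\[
(ab)_{x,z}=\lim_F\sum_{y\in F}a_{x,y}b_{y,z},\qquad
a_{x,y}b_{y,z}=\lim_f\,(afb)_{x,z}.
\]
Here $F$ increases through the finite sets, and $f$ decreases through the functions in $C_c(X)$ with $0\le f\le1$ and $f=1$ near $y$. Indeed, both nets are eventually equal to the stated limits when $a\in C_c(G)$, and all terms have norm at most $\|a\|\|b\|$. The three assertions now follow from Theorem~\ref{T:spec}(2), since the fibres are closed.
\end{proof}

\begin{remark}
The proofs so far are unchanged for a twist over $G$, with sections of the associated line bundle in place of functions on $G$. By~\cite{Ren} and~\cite{Tak}, Theorem~\ref{T:spec} therefore applies to every Cartan subalgebra of a separable nuclear C$^*$-algebra.
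\end{remark}

\section{Bimodules in $O_n$}\label{S:Cuntz}

Let $2\le n<\infty$, let $X=\{1,\dots,n\}^{\mathbb N}$, and let $S$ be the backward shift. The Cuntz groupoid $G_n$ has a basis of compact open sets
\[
U_{\alpha,\beta}=\{(\alpha w,|\alpha|-|\beta|,\beta w)\mid w\in X\},
\]
indexed by pairs of finite words. It is amenable, and $C^*_r(G_n)=O_n$. The characteristic functions of the $U_{\alpha,\beta}$ are the Cuntz partial isometries $S_\alpha S_\beta^*$, which span a dense subspace.

The set $K_{x,y}=\{k\mid(x,k,y)\in G_n\}$ has at most one point unless $x$ and $y$ are eventually periodic. In that case it is empty or a coset of $p\bbZ$, where $p$ is the least eventual period of $y$. Through
\[
a_{x,y}\sim\sum_k a(x,k,y)z^k,
\]
we identify $A_{x,y}$ isometrically with the space of functions in $C(\bbT)$ whose Fourier coefficients vanish off $K_{x,y}$.

Call $k$ a \emph{frequency} of a subspace of $C(\bbT)$ if some member of the subspace has non-zero $k$th Fourier coefficient. For a field $V$, let
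\[
\sigma(V)=\{(x,k,y)\mid k\text{ is a frequency of }V_{x,y}\}.
\]
If $V$ is the field of a bimodule $B$, then $\sigma(V)=\sigma(B)$.

\begin{theorem}\label{T:Cuntz}
A field $V$ on $G_n$ is the field of a bimodule, necessarily unique, if, and only if,
\begin{enumerate}
\item $\sigma(V)$ is open, and
\item for every compact $K\subseteq\sigma(V)$ and $\eps>0$, we have $\dist(z^k,V_{x,y})<\eps$ for all but finitely many $(x,k,y)\in K$.
\end{enumerate}
\end{theorem}

Thus a bimodule with spectrum $P$ amounts to a choice, for each of the countably many pairs of eventually periodic points, of a closed subspace of $C(\bbT)$ with the frequencies prescribed by $P$. Condition (2) is the only constraint on these choices.

\begin{proof}
We claim that for $a\in O_n$, $K\subseteq G_n$ compact and $\eps>0$,
\begin{equation}\label{finite}
\|a_{x,y}-a(x,k,y)z^k\|<\eps\quad\text{for all but finitely many }(x,k,y)\in K.
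\end{equation}
By linearity and density, it suffices to take $a=S_\alpha S_\beta^*$ and $K=U_{\mu,\nu}$. Put $j=|\alpha|-|\beta|$ and $k=|\mu|-|\nu|$. The left side of~\eqref{finite} is zero unless $j\ne k$ and $(x,j,y)\in U_{\alpha,\beta}$. In that case $S^{|\alpha|+|\nu|}x=S^{|\beta|+|\nu|}y=S^{|\beta|+|\mu|}x$. The two outer exponents differ, so only finitely many $x$ qualify. This proves the claim.

Let $V$ be the field of $B$. Then (1) holds. Each point of $\sigma(B)$ has a compact neighborhood on which $|b|\ge1$ for some $b\in B$. On this neighborhood, $\dist(z^k,V_{x,y})\le\|b_{x,y}-b(x,k,y)z^k\|$. So (2) follows from~\eqref{finite} and compactness.

Conversely, assume (1) and (2). By Theorem~\ref{T:spec}, we need only show that $V$ is open. Suppose that $\dist(a_{x,y},V_{x,y})<t'<t$. By Fej\'er's theorem there is a trigonometric polynomial $\sum c_kz^k$, involving only frequencies of $V_{x,y}$, at distance less than $t'$ from $a_{x,y}$. For each $k$ which occurs, choose a basic set $U_k$ with $(x,k,y)\in U_k\subseteq\sigma(V)$, and put $b=\sum c_k\chi_{U_k}$. Proposition~\ref{P:field}, applied to the zero bimodule, shows that $\|(a-b)_{x',y'}\|<t'$ near $(x,y)$. By (2), $\dist(b_{x',y'},V_{x',y'})<t-t'$ for all but finitely many pairs $(x',y')$. After removing the exceptional pairs other than $(x,y)$, we have a neighborhood of $(x,y)$ on which $\dist(a_{x',y'},V_{x',y'})<t$.
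\end{proof}

The equivalence of the first three conditions below is Theorem 1 of~\cite{HP}.

\begin{corollary}
For a bimodule $B\subseteq O_n$, the following are equivalent:
\begin{enumerate}
\item $B$ is reflexive.
\item $B$ is generated by Cuntz partial isometries.
\item $B$ is gauge invariant.
\item $B_{x,y}$ is rotation invariant for all eventually periodic $x$ and $y$.
\end{enumerate}
\end{corollary}

\begin{proof}
The gauge automorphisms are given by $a(x,k,y)\mapsto\lambda^ka(x,k,y)$, so they rotate each fibre. Hence (1) and (2) each imply (3), and (3) implies (4). Assume (4). By Fej\'er's theorem, each $B_{x,y}$ consists of all functions whose Fourier coefficients vanish off $\{k\mid(x,k,y)\in\sigma(B)\}$. The bimodule $A(\sigma(B))$ has these same fibres, as does the bimodule generated by the $S_\alpha S_\beta^*$ with $U_{\alpha,\beta}\subseteq\sigma(B)$. By Theorem~\ref{T:spec}, both equal $B$.
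\end{proof}

\begin{example}
A bimodule can have spectrum $G_n$ and yet contain no Cuntz partial isometry. List the pairs for which $K_{x,y}$ is infinite as $(x_m,y_m)$, $m\ge1$. Write $K_{x_m,y_m}=k_m+p_m\bbZ$ with $0\le k_m<p_m$, and let
\[
B=\Bigl\{a\in O_n\Bigm|\sum_{|j|\le m}a(x_m,k_m+jp_m,y_m)=0\text{ for all }m\Bigr\}.
\]
Then $B=A(V)$, where $V_{x_m,y_m}$ is the kernel of the $m$th functional and the other fibres are full. Clearly $\sigma(V)=G_n$. The norm of the $m$th functional is the Lebesgue constant $\Lambda_m$, so $\dist(z^k,V_{x_m,y_m})\le1/\Lambda_m$ for $k\in K_{x_m,y_m}$. Since $\Lambda_m\to\infty$, Theorem~\ref{T:Cuntz} applies, and $\sigma(B)=G_n$. On the other hand, each $U_{\alpha,\beta}$ contains a point $(x_m,k,y_m)$ with $m>|k|$, and the $m$th functional takes the value $1$ at $S_\alpha S_\beta^*$.
\end{example}

\section{The spectral theorem without amenability}\label{S:fail}

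For a discrete group $\Gamma$, let $\lambda$ be the left regular representation and $L(\Gamma)$ the von Neumann algebra it generates. We write $a(g)$ for the Fourier coefficients of $a\in L(\Gamma)$. All our counterexamples come from the following theorem.

\begin{theorem}\label{T:group}
There are a finitely generated exact group $\Gamma$, an element $a\in C^*_r(\Gamma)$ and a normal functional $\varphi$ on $L(\Gamma)$ such that $\varphi(a)\ne0$, although $\varphi(\lambda_g)=0$ whenever $a(g)\ne0$.
\end{theorem}

We assemble $\Gamma$ from finite abelian groups, following the pattern of a graph of large girth. The use of a telescoping series of averages is suggested by the proof of Lafforgue and de la Salle~\cite{LdlS} that higher rank lattices fail the approximation property. Fix the constants
\[
\ell=2^{19},\quad R=6\ell,\quad m_k=2^{23}4^k,\quad N_k=(8m_k)^{10},\quad d_k=8N_k,\quad q_k=2^{d_k}
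\]
for $k\ge0$. Note that $N_{k+1}=2\ell N_k$ and $R<m_k/2$. Take disjoint sets $I_k$ and $E_k$ with $|I_k|=N_k/m_k$ and $|E_k|=N_k$, and put $I=\bigcup I_k$ and $E=\bigcup E_k$.

\begin{proposition}\label{P:graph}
There is a bipartite graph $\Theta$ on $I\cup E$, with no cycle of length less than $10$, such that:
\begin{enumerate}
\item each $e\in E_k$ has one neighbor in $I_k$, has $\ell$ neighbors in $I_{k+1}$, and has no others;
\item each $v\in I_k$ has $m_k$ neighbors in $E_k$ and, if $k\ge1$, has $m_k/2$ neighbors in $E_{k-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use a switching argument in the manner of Erd\H{o}s and Sachs~\cite{ES}. Add the layers in the order $I_0,E_0,I_1,E_1,\dots$. Suppose that there is no short cycle so far, and that $E_k$ is to be joined to $I_k$ or to $I_{k+1}$. The degree sums agree, since $|I_k|m_k=N_k$ and $|I_{k+1}|m_{k+1}/2=\ell N_k$. So the layers can be joined if multiple edges are allowed. There are at least $N_k$ new edges, and all degrees in the resulting finite graph are at most $2m_k$. Choose the new edges so that $(c_2,c_4,c_6,c_8)$ is lexicographically least, where $c_j$ is the number of cycles of length $j$.

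Suppose that a shortest cycle has length $j\le8$. It contains a new edge $uw$. At most $4(2m_k)^9<N_k$ edges have an end within distance $8$ of $\{u,w\}$. So there is a new edge $u'w'$, with $u'$ in the layer of $u$, which has no such end. Replace $uw$ and $u'w'$ by $uw'$ and $u'w$. This preserves the degrees and destroys a cycle of length $j$.

By the choice of $u'w'$, a newly created cycle of length at most $8$ must consist of both added edges, a path from $u$ to $w$, and a path from $u'$ to $w'$. Each of these paths forms a cycle of the former graph with one of the deleted edges. So the new cycle has length at least $2j$. This contradicts minimality.
\end{proof}

Write $e\sim v$ for adjacency. Since $\Theta$ has no cycles of length $4$ or $6$, two elements of $E$ have at most one common neighbor. For the same reason, if every two members of a subset of $E$ have a common neighbor, then the whole subset has one.

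Choose distinct irreducible polynomials $\pi_e\in\bbF_2[t]$, of degree $d_k$ for $e\in E_k$. This is possible because there are at least $2^d/2d$ irreducible polynomials of degree $d$. Let $L_e$ be the dual of the vector space $\bbF_2[t]/(\pi_e)$, a group of order $q_k$. For $v\in I_k$, let $H_v$ be the dual of the space of polynomials of degree less than $3d_k$. When $e\sim v$, the dual of reduction modulo $\pi_e$ embeds $L_e$ in $H_v$. These subgroups have two properties.
\begin{itemize}
\item[(H1)] The sum of any three of the subgroups $L_e$ of $H_v$ is direct.
\item[(H2)] Any $R$ of the subgroups $L_e$ of $H_v$ generate $H_v$.
\end{itemize}
The first is the Chinese remainder theorem. The second holds because a product of $R$ of the polynomials $\pi_e$ with $e\sim v$ has degree at least $Rd_k/2\ell=3d_k$.

Let $\Gamma$ be the quotient of the free product of the $H_v$ obtained by identifying, for each $e$, the $\ell+1$ copies of $L_e$.

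\begin{proposition}\label{P:group}
Each $H_v$ embeds in $\Gamma$. Moreover:
\begin{enumerate}
\item If $1\ne g\in L_e$, then $g\in H_v$ only for $v\sim e$, and $g\notin L_f$ for $f\ne e$.
\item If $e$ and $f$ have no common neighbor, then $L_e$ and $L_f$ generate their free product.
\item $\Gamma$ is finitely generated and exact.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Y$ be the cone over $\Theta$ with apex $o$; it has one triangle $oev$ for each pair $e\sim v$. The inclusions $1\subseteq L_e\subseteq H_v$ define a simple complex of groups over $Y$, whose direct limit is $\Gamma$. We use two metrics. In the first, each triangle is Euclidean, with angles $\pi/4,\pi/2,\pi/4$ at $o,e,v$. In the second it is hyperbolic, with angles $\pi/5,\pi/2,\pi/4$.

The links in the local developments are as follows. At $o$ the link is $\Theta$, of girth at least $10$. At $e$ it is the complete bipartite graph on $L_e$ and the neighbors of $e$, of girth $4$. At $v$ it is the graph which joins each $h\in H_v$ to the cosets $hL_e$, $e\sim v$. A cycle of length $4$ or $6$ in this graph would give a relation among two or three distinct $L_e$, so by (H1) its girth is at least $8$. In both metrics, then, every injective loop in a link has length at least $2\pi$.

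A simple complex of groups satisfying this link condition, over a simply connected $2$-complex with finitely many shapes, is developable. Its development with respect to the direct limit is CAT$(0)$ in the Euclidean case and CAT$(-1)$ in the hyperbolic case~\cite[II.5.6 and II.12.28]{BH}. Thus the $H_v$ embed in $\Gamma$, and $\Gamma$ acts on a simplicial complex $Z$, carrying both metrics, with strict fundamental domain $Y$. The stabilizer of $v$ is $H_v$. The stabilizer of $e$, and of each edge $ev$, is $L_e$. Points of $Y\setminus\Theta$ have trivial stabilizer.

(1) The fixed set $T$ of $g$ is convex, so it is a connected subgraph of $\Gamma\Theta$. Give each translate of an edge $fv$ the label $f$. The edges of $\Gamma\Theta$ at a translate of $f$ all have label $f$. Since $H_v$ is abelian, every edge with label $f$ at a vertex $hv$ has stabilizer $hL_fh^{-1}$. By (H1), the edges of $T$ at $hv$ therefore all have the same label. As $T$ is connected and contains the edges of $\Theta$ at $e$, all its edges have label $e$. So $T$ contains no $f\in E\setminus\{e\}$, and it contains $v\in I$ only if $v\sim e$.

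(2) Use the Euclidean metric. The distance from $e$ to $f$ in $\Theta$ is at least $4$, so the path $e,o,f$ is locally geodesic at $o$. If $1\ne g\in L_e$, the path $o,e,go$ has angle $\pi$ at $e$, and the same holds for $f$. Hence, for an alternating word $g_1g_2\cdots g_j$ beginning in $L_e$, the path
\[
o,\ e,\ g_1o,\ g_1f,\ g_1g_2o,\ \dots,\ g_1\cdots g_jo
\]
is a local geodesic. In a CAT$(0)$ space it is a geodesic, so $g_1\cdots g_j\ne1$. Words beginning in $L_f$ are treated in the same way.

(3) By (H2) and induction on $k$, the finitely many groups $H_v$ with $v\in I_0$ generate $\Gamma$. Horbez and Huang~\cite[Theorem 1]{HH} prove that a countable group is boundary amenable, that is, exact, if it acts discretely by simplicial isometries, with boundary amenable vertex stabilizers, on a connected piecewise hyperbolic CAT$(-1)$ simplicial complex having countably many simplices in finitely many isometry types. This applies to $Z$ with the second metric: the vertex stabilizers are finite, and the action is discrete because $o$ has trivial stabilizer.
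\end{proof}

Let $P_e$ and $P_v$ be the projections obtained by averaging $\lambda$ over $L_e$ and over $H_v$. Put
\[
Q_k=m_k\sum_{v\in I_k}P_v,\qquad T_k=\sum_{e\in E_k}P_e-Q_k-\tfrac12Q_{k+1}.
\]

\begin{proposition}\label{P:norm}
$\|T_k\|\le R+1$ for all $k$.
\end{proposition}

\begin{proof}
Write $N=N_k$ and $\eps=2q_k^{-1/2}=2^{1-4N}$. For $v\in I_k\cup I_{k+1}$, let $E(v)$ be the set of neighbors of $v$ in $E_k$; it has more than $R$ elements. The $P_e$ with $e\in E(v)$ commute, and by (H2) the product of any $R$ or more of them is $P_v$. Thus
\begin{equation}\label{poly}
T_k=\sum_{e\in E_k}P_e-\sum_{v\in I_k\cup I_{k+1}}|E(v)|\prod_{e\in E(v)}P_e.
\end{equation}
The absolute values of the coefficients add up to $(\ell+2)N$.

Suppose that $e,f\in E_k$ have no common neighbor. In $\ell^2(L_e*L_f)$, the ranges of $P_e$ and $P_f$ have orthonormal bases indexed by cosets. In these bases $q_kP_eP_f$ is a corner of the adjacency operator of the $q_k$-regular Bass--Serre tree, whose norm is $2\sqrt{q_k-1}$. So $\|P_eP_f\|\le\eps$, by Proposition~\ref{P:group}(2). In particular, $\|[P_e,P_f]\|\le2\eps$ for all $e,f\in E_k$.

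Fix an order on $E_k$. For $J\subseteq E_k$, let $W_J$ be the product, in that order, of the factors $P_e$ for $e\in J$ and $1-P_e$ for $e\notin J$. Summing over one factor at a time gives
\[
\sum_JW_J^*W_J=1.
\]
Moving $P_e$ past at most $N$ factors gives $\|W_JP_e-\chi_J(e)W_J\|\le2N\eps$. Let $Q$ be a formal product of at most $N$ factors of the form $P_e$ or $1-P_e$, and let $Q(J)$ be the number obtained by substituting $\chi_J(e)$ for $P_e$. Then
\begin{equation}\label{subst}
\|W_JQ-Q(J)W_J\|\le2N^2\eps.
\end{equation}
Define $T_k(J)$ by the same substitution in~\eqref{poly}.

Call $J$ \emph{good} if, for some $v$, either $J=E(v)$, or $J\subseteq E(v)$ and $|J|<R$. In the first case $T_k(J)=0$, since distinct sets $E(v)$ share at most one point. In the second case $T_k(J)=|J|$. So for good $J$ we have $0\le T_k(J)\le R$, and by~\eqref{subst},
\[
\|W_JT_k-T_k(J)W_J\|\le2(\ell+2)N^3\eps.
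\]

If $J$ is not good, there are two possibilities. It may contain $e$ and $f$ with no common neighbor; then let $Q=P_eP_f$. Otherwise it contains distinct $e_1,\dots,e_R$ in some $E(v)$ and omits some $f\in E(v)$; then let $Q=P_{e_1}\cdots P_{e_R}(1-P_f)$, which is the zero operator. Either way $Q(J)=1$ and $\|Q\|\le\eps$. So~\eqref{subst} gives $\|W_J\|\le3N^2\eps$, and $\|W_JT_k\|\le3(\ell+2)N^3\eps$.

Since $T_k=\sum_JW_J^*W_JT_k$, we conclude that
\[
\Bigl\|T_k-\sum_{J\text{ good}}T_k(J)W_J^*W_J\Bigr\|\le2^N\cdot3(\ell+2)N^3\eps\le1.
\]
The sum over good $J$ lies between $0$ and $R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:group}]
By Proposition~\ref{P:norm}, the series
\[
a'=Q_0+\sum_{k\ge0}(-\tfrac12)^kT_k
\]
converges in $C^*_r(\Gamma)$. Its partial sums telescope to
\[
\sum_{k<j}(-\tfrac12)^k\sum_{e\in E_k}P_e+(-\tfrac12)^jQ_j.
\]
The Fourier coefficients of $Q_j$ are at most $N_j/q_j^3$, which tends to $0$. Put $a=a'-a'(1)1$. By Proposition~\ref{P:group}(1),
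\[
a(g)=\begin{cases}
(-\frac12)^k/q_k,&\text{if }g\in L_e\setminus\{1\}\text{ with }e\in E_k,\\
0,&\text{otherwise.}
\end{cases}
\]

Let $\varphi_v$ be the vector state given by the normalized characteristic function of $H_v$, so that $\varphi_v(b)=\sum_{g\in H_v}b(g)$. Since $|I_k|\ell^{-k}=2^{-k}|I_0|$, the series
\[
\varphi=\sum_{k\ge0}(-1/\ell)^k\sum_{v\in I_k}\varphi_v
\]
converges in norm to a normal functional. If $1\ne g\in L_e$ and $e\in E_k$, then Proposition~\ref{P:group}(1) gives
\begin{equation}\label{cancel}
\varphi(\lambda_g)=(-1/\ell)^k+\ell(-1/\ell)^{k+1}=0.
\end{equation}

For $v\in I_0$ we have $\varphi_v(a)=m_0(1-q_0^{-1})$. For $v\in I_k$ with $k\ge1$,
\begin{align*}
\varphi_v(a)&=m_k(-\tfrac12)^k(1-q_k^{-1})+\tfrac12m_k(-\tfrac12)^{k-1}(1-q_{k-1}^{-1})\\
&=m_k(-\tfrac12)^k(q_{k-1}^{-1}-q_k^{-1}).
\end{align*}
As $|I_k|m_k=(2\ell)^kN_0$, it follows that
\[
\varphi(a)=N_0\Bigl(1-q_0^{-1}+\sum_{k\ge1}(q_{k-1}^{-1}-q_k^{-1})\Bigr)=N_0\ne0.\qedhere
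\]
\end{proof}

Every countably infinite group has a free minimal action on the Cantor set with an invariant probability measure~\cite{Ele}. Fix such an action of $\Gamma$ on $X$.

\begin{corollary}\label{C:fail}
Let $\Gamma$ be the group constructed above.
\begin{enumerate}
\item The groupoid $G=\Gamma\ltimes X$ is principal and minimal, and $C^*_r(G)$ is exact, but $C^*_r(G)$ contains a bimodule which is not reflexive.
\item For every free measure preserving action of $\Gamma$ on a standard probability space $\Omega$, there is a weak$^*$ closed $L^\infty(\Omega)$-bimodule in $L^\infty(\Omega)\rtimes\Gamma$ which is not determined by its support.
\item The Fourier algebra $\mathrm A(\Gamma)$ contains a function $u$ which is not in the closure of $u\mathrm A(\Gamma)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\Sigma=\{g\mid a(g)\ne0\}$. For (2), compose $\varphi$ with the trace preserving expectation onto $L(\Gamma)$. The result is a normal functional $\Phi$ with $\Phi(f\lambda_g)=\varphi(\lambda_g)\int f$. It annihilates the weak$^*$ closed span of the spaces $L^\infty(\Omega)\lambda_g$, $g\in\Sigma$. This bimodule has the same support as $a$, namely the union of the graphs of the $g\in\Sigma$. It does not contain $a$, since $\Phi(a)\ne0$.

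For (1), let $B$ be the norm closed span of the spaces $C(X)\lambda_g$, $g\in\Sigma$. Then $\sigma(B)=\Sigma\times X$, so $a\in A(\sigma(B))$. With $\Omega=X$, the functional $\Phi$ shows that $a\notin B$. The algebra $C(X)\rtimes_r\Gamma$ is exact because $\Gamma$ is.

For (3), let $u(g)=\varphi(\lambda_g)$. As a functional on $\mathrm A(\Gamma)=L(\Gamma)_*$, the element $a$ annihilates $uw$ for every finitely supported $w$, and hence for every $w\in\mathrm A(\Gamma)$. It does not annihilate $u$.
\end{proof}

The property which fails in (3) is Ditkin's condition at infinity; the question whether it always holds goes back to Eymard~\cite{Eym}.

For free actions, the approximation property of Haagerup and Kraus~\cite{HK} suffices for the spectral theorem~\cite{BEFPR}. In the presence of isotropy it does not.

\begin{corollary}
Theorem~\ref{T:spec}(2) fails for the groupoid of a minimal action, on the Cantor set, of a countable group with the approximation property.
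\end{corollary}

\begin{proof}
Let $\widetilde\Gamma$ be the free product of the $H_v$. It is an increasing union of virtually free groups, so it has the approximation property. Let it act on $X$ through its quotient $\Gamma$.

Let $a_v$ be the restriction of $a$ to $H_v$, regarded as an element of $C^*_r(\widetilde\Gamma)$. For $v\in I_k$ with $k\ge1$, we have
\[
a_v=\sum_{e\sim v}x_eP_e+\varphi_v(a)1,
\]
where $x_e=(-\frac12)^j$ for $e\in E_j$, and $\sum_{e\sim v}x_e=0$. By (H2), a non-trivial character of $H_v$ is trivial on fewer than $R$ of the $L_e$. So $\|a_v\|\le2^{1-k}R+|\varphi_v(a)|$, which tends to $0$ as $k\to\infty$. Also $\sum_v\|a_v\|_2^2=(\ell+1)\|a\|_2^2<\infty$. The $a_v$ are free and have trace zero, so Voiculescu's inequality (see~\cite[Proposition 7.1]{Jun}) gives, for finite sums,
\[
\Bigl\|\sum a_v\Bigr\|\le\max\|a_v\|+2\Bigl(\sum\|a_v\|_2^2\Bigr)^{1/2}.
\]
Hence $\tilde a=\sum_va_v$ converges in $C^*_r(\widetilde\Gamma)$.

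For $1\ne g\in L_e$, let $b_g=\sum_{v\sim e}\lambda_{g_v}$, where $g_v$ is the copy of $g$ in $H_v$. All the $g_v$ act on $X$ in the same way, so the closed span $B$ of the spaces $C(X)b_g$ is a bimodule. Since $\Gamma$ acts freely, the arrows from $y$ to $gy$ correspond to the preimages of $g$ in $\widetilde\Gamma$. On these arrows $\tilde a$ agrees with $a(g)b_g$ if $a(g)\ne0$, and with $0$ otherwise. Thus $\tilde a_{x,y}\in B_{x,y}$ for all $x$ and $y$.

Define $\tilde\varphi$ on $L(\widetilde\Gamma)$ by the same series as $\varphi$. Then $\tilde\varphi(b_g)=0$ by~\eqref{cancel}, while $\tilde\varphi(\tilde a)=\varphi(a)\ne0$. Extending $\tilde\varphi$ by means of the invariant measure, as in Corollary~\ref{C:fail}, we find that $\tilde a\notin B$.
\end{proof}

\begin{remark}
Amenability is not necessary for Theorem~\ref{T:spec}(2), as the free actions in~\cite{BEFPR} show. We do not have an intrinsic description of all the groupoids for which that statement holds.
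\end{remark}

\end{document}
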